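\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\bX}{\mathbf X}
\newcommand{\tG}{\widetilde G}\newcommand{\tK}{\widetilde K}
\newcommand{\sfp}{\mathsf p}\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}\newcommand{\vphi}{\varphi}
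\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\gen}{\mathrm{gen}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[A second moment on $U(2,1)\times U(1,1)$ and non-vanishing]{Bessel Periods on $U(2,1)\times U(1,1)$, a Second Moment and Non-Vanishing of Central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi'$ be a holomorphic cuspidal representation of $U(1,1)$ of weight $k$. Michel, Ramakrishnan and Yang considered a family of about $(kN)^3$ holomorphic cuspidal representations $\pi$ of $U(2,1)$ of level $N$, and proved that $L(1/2,\pi_E\times\pi'_E)\neq0$ for $\gg(kN)^\delta$ of them, for a small $\delta>0$. We replace $\delta$ by $2-\eps$, uniformly in the weight and the level. The same bound holds for each of about $kN$ central characters, and for almost all of these we obtain the optimal exponent $3-\eps$. The main step is a bound for the second moment which has Lindel\"of strength on average over the central character. It is proved by restricting a Siegel Eisenstein series on $U(2,2)$ to $U(2,1)$.
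\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{\bf Introduction}

To show that many members of a family of $L$-functions are non-zero at the central point, one usually bounds a first moment from below and a second moment from above. For modular forms of prime level this was done by Duke \cite{Duke}, and Iwaniec and Sarnak \cite{IS} obtained a positive proportion. In higher rank a relative trace formula often gives the first moment, but the second is rarely available. One then has to bound the terms individually, and the resulting count is a small power of the size of the family.

This is what happens in the work of Michel, Ramakrishnan and Yang \cite{MRY} on $U(2,1)\times U(1,1)$. Their family has $\asymp(kN)^3$ members, and they find $\gg(kN)^\delta$ non-zero central values. They state that any $\delta<1/82$ is admissible, and their final computation gives any $\delta<1/74$. They also record the count $(kN)^{-\eps}kN^2$ as a consequence of a conjectural lower bound for adjoint $L$-values. We know of no later improvement. In this paper we estimate the second moment and deduce the unconditional count $(kN)^{2-\eps}$.

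\subsection{The main assumptions}\label{assumptions}
Let $E$ be an imaginary quadratic field and let $V=Ee_1\oplus Ee_0\oplus Ee_{-1}$ carry the Hermitian form $\ip{e_a,e_b}=\delta_{a+b,0}$. Let $G=U(V)$, with centre $Z$, and let $G'=U(V')$, where $V'=Ee_1\oplus Ee_{-1}$. We fix a compact open subgroup $K=\prod_pK_p$ of $G(\A_f)$ containing the maximal compact subgroup of $Z(\A_f)$. We also fix a finite set $S$ of primes, containing $2$ and the ramified primes, outside which $K_p$ is the stabilizer of the standard lattice.

Let $k=2\kappa\ge10$ be even, and let $N$ be $1$ or an inert prime outside $S$. Write elements of $G(\R)$ as matrices in the basis $(e_1+e_{-1})/\sqrt2$, $e_0$, $(e_1-e_{-1})/\sqrt2$. For an integer $j$ with $|j|<k/10$, let $D_{k,j}$ be the holomorphic discrete series having a unit vector $v_j$ with
\begin{equation}\label{coef}
\ip{gv_j,v_j}=g_{22}^{\kappa+j}\,\overline{g_{33}}^{\,-k}(\det g)^{-\kappa}
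\end{equation}
(see \cite[\S4.1]{MRY}). Its Harish-Chandra parameter is $(\kappa-1,j+1,-\kappa)$ and its formal degree is $\asymp k^3$. We consider the following data.

\begin{itemize}
\item[--] A cuspidal representation $\pi'$ of $G'(\A)$ with trivial central character, with a non-zero vector fixed by $K\cap G'(\A_f)$, and with cuspidal base change $\pi'_E$. Its archimedean component is the discrete series of weight $k$ having the restriction of \eqref{coef} as a matrix coefficient.
\item[--] The set $\cX$ of characters $\omega$ of $Z(\Q)\backslash Z(\A)$ which are trivial on $K_p\cap Z(\Q_p)$ for $p\ne N$, are trivial on the elements of $Z(\Q_N)$ congruent to $1$ modulo $N$, and satisfy $\omega_\infty(z)=z^j$ with $|j|<k/10$. One has $|\cX|\asymp kN$.
\item[--] For $\omega\in\cX$, the set $\cA(\omega)$ of cuspidal representations $\pi$ of $G(\A)$ with central character $\omega$ such that $\pi_\infty\simeq D_{k,j}$, $\pi_p^{K_p}\neq0$ for $p\neq N$, and $\pi_N\simeq\St_{\omega_N}$. Here $\St_1$ is the Steinberg representation and $\St_\chi$ is its analogue with central character $\chi$, defined in \S\ref{secN}.
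\end{itemize}
Conditions at $N$ are void when $N=1$. We have $|\cA(\omega)|\ll(kN)^3$, because each member contributes to the cohomology of a fixed Picard surface with coefficients in one local system of rank $O((kN)^3)$.

The family $\cA^{\mathrm n}_k(N)$ of \cite{MRY} is $\cA(1)$. To see this, take for $K$ the maximal compact subgroup used there, conjugated at the level $N'$ of $\pi'$ by the element $\widetilde{\mathfrak n}$ of \cite[\S4]{MRY}. The conditions $k>32$ and $N'\ge10^6$ imposed there are not needed here.

\subsection{Quantitative non-vanishing}
Put
\[
R(\omega)=|\{\pi\in\cA(\omega):\ L(1/2,\pi_E\times\pi'_E)\neq0\}|.
\]
In the three theorems below, $C_0$ is a large constant depending only on $E$ and $K$. We assume that $kN\ge C_0$, and that $N=1$ or $N\geq C_0$. The implied constants depend only on $E$, $K$ and $\eps>0$.

\begin{thm}\label{thmA}
For every $\omega\in\cX$, and in particular for $\omega=1$, we have
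\[
R(\omega)\gg(kN)^{2-\eps}.
\]
\end{thm}

This is obtained by keeping one term in the next estimate.

\begin{thm}\label{thmB}
We have $R(\omega)\geq1$ for all $\omega\in\cX$, and
\[
\frac1{|\cX|}\sum_{\omega\in\cX}\frac{(kN)^3}{R(\omega)}\ll(kN)^\eps.
\]
Hence, for any $\theta>0$, one has $R(\omega)\ge(kN)^{3-\theta}$ for all $\omega\in\cX$ outside a subset of proportion $O((kN)^{-\theta+\eps})$.
\end{thm}

\subsection{The second moment}
Both results rest on the following bound.

\begin{thm}\label{thmC}
We have
\[
\sum_{\omega\in\cX}\ \sum_{\pi\in\cA(\omega)}\frac{|L(1/2,\pi_E\times\pi'_E)|^2}{L(1,\pi,\Ad)}\ll(kN)^{4+\eps}.
\]
\end{thm}

\begin{remark}
The analytic conductor of these $L$-functions is $\asymp(kN)^8$. The value $k^8N^4$ is printed in \cite{MRY}, but the Steinberg representation of $\GL_3(E_N)$ has conductor exponent $2$ and the residue field has $N^2$ elements. Thus the first moment and the convexity bound lead only to $R(\omega)\gg(kN)^{1-\eps}$, even if one grants the expected lower bound for $L(1,\pi,\Ad)$.
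\end{remark}

\begin{remark}
One expects $R(\omega)\gg(kN)^3$ for every $\omega$. We do not prove this. The factor $(kN)^\eps$ remains in Theorem \ref{thmB}, and for a prescribed $\omega$ we reach only the exponent $2$. A power saving over $(kN)^4$ in the inner sum of Theorem \ref{thmC} would give a subconvex bound for every member of $\cA(\omega)$.
\end{remark}

\subsection{Relations to other works}
The central values are Dirichlet polynomials of length $(kN)^4$. This is far shorter than the range in which the general large sieve for $\GL_n$ is known to be sharp \cite{PT}. We interpret the moment as a restriction norm instead. The use of restriction norms to bound moments comes from Bernstein and Reznikov \cite{BR}, Li and Young \cite{LY}, and Nelson and Venkatesh \cite{NV}; the last paper also suggested our archimedean test vector. The zeta integral is due to Morimoto and Soudry \cite{MS}, in the line of Gelbart and Piatetski-Shapiro \cite{GPS}. The control of mass in a cusp through Hecke relations is an idea of Soundararajan \cite{Sou}; see also de Faveri and Shem-Tov \cite{dFST}. For the first moment we use the relative trace formula and the archimedean test function of \cite{MRY}. We estimate its geometric side afresh, since we need general central characters and Hecke operators at split primes.

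\subsection{Idea of proofs and structure of the paper}
Let $\cE$ be a Siegel Eisenstein series on $U(2,2)$ induced from $\pi'_E$. Its inner product over $G(\Q)\backslash G(\A)$ with a generic form in the packet of $\pi$ is proportional to $L(1/2,\pi_E\times\pi'_E)$. In \S\ref{seclocal} we choose a single section for which every $\pi$ in every $\cA(\omega)$ receives weight $\gg(kN)^{-4}$. This holds on average over the translates of the section by a fixed compact subset of $U(2,2)(\A)$. Bessel's inequality then reduces Theorem \ref{thmC} to a bound for the mass of $\cE$ on a tube of fixed width (\S\ref{secspec}).

At height $y$ in the cusp this tube covers its image about $y$ times, so we must show that the mass of $\cE$ there decays like $1/y$. This is done in \S\ref{secgeo} with the Hecke operator $\diag(q,q,1,1)$, whose eigenvalue on $\cE$ is at least $2$ whatever $\pi'$ is.

The first moment is treated in \S\ref{secfirst}. Its twist at split primes shows that a positive proportion of it comes from representations whose Hecke eigenvalues at small primes are not too small. For those we prove $L(1,\pi,\Ad)\gg(kN)^{-\eps}$ in \S\ref{secfinal}, and the Cauchy--Schwarz inequality finishes the proof.

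\section{\bf Notations and Automorphic Input}

\subsection{Conventions}
Put $\cC=kN$ and $[G]=G(\Q)\backslash G(\A)$, and similarly for other groups. Implied constants may depend on $E$ and $K$. We write $A\lesssim B$ if $A\ll_\eps\cC^\eps B$ for every $\eps>0$. Haar measures are fixed, and give volume $1$ to the standard maximal compact subgroups at the primes outside $S$. Let $\Sigma$ consist of $\infty$, the primes in $S$, and $N$. All representations that we meet are tempered, so the finite Euler factors in $\Sigma$ affect our $L$-values only by factors $\asymp1$. We abbreviate
\[
L_\pi=|L(1/2,\pi_E\times\pi'_E)|,\qquad A_\pi=L(1,\pi,\Ad)=L(1,\pi_E,\As^-).
\]
In \S\S\ref{secgeo}--\ref{secfinal} we fix a small $\delta>0$, on which constants may depend. We put $Q=\cC^\delta$ and let $\cQ$ be the set of split primes in $[Q,2Q]$. There we may assume that $\cC$ is large in terms of $\delta$, since only finitely many representations occur for bounded $\cC$.

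\subsection{The representation $\pi'$}
The adjoint group of $G'$ is $\PGL_2$. So the forms in $\pi'$ are restrictions of forms in a cuspidal representation $\pi_1$ of $\PGL_2(\A)$ of weight $k$, unramified outside $S$ and of bounded conductor. Put $\tau=\pi'_E=\pi_{1,E}$, and let $\eta$ be the quadratic character of $E$. As $\tau$ is cuspidal, $\pi_1\not\simeq\pi_1\otimes\eta$, and restriction preserves norms up to a constant. These representations are tempered by Deligne's theorem. We have
\[
L(s,\tau,\As)=L(s,\Sym^2\pi_1)L(s,\eta),
\]
and the completion of this function is entire. By \cite{HL} and convexity, the values at $1$ of $L(s,\Sym^2\pi_1)$ and $L(s,\Sym^2\pi_1\otimes\eta)$, their inverses and their derivatives are all $\lesssim1$.

\begin{lemma}\label{lemGL2}
Let $(F,\sigma)$ be $(\Q,\pi_1)$ or $(E,\tau)$. Let $B_2$ be the Borel subgroup of $\PGL_2$, and let $u(g)=|t|_F$ if $g$ has Iwasawa torus part $\diag(t,1)$. Suppose that $\vphi\in\sigma$ is spherical outside $\Sigma$, has level dividing a fixed multiple of $N$, and has archimedean types of highest weight $O(k)$. Then
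\[
\int_{B_2(F)\backslash\PGL_2(\A_F)}u^{1+\eps}|\vphi|^2\ll_\eps\cC^{O(\eps)}\|\vphi\|^2.
\]
\end{lemma}

\begin{proof}
By the Rankin--Selberg computation, the integral with $u^s$ in place of $u^{1+\eps}$ is a constant times
\[
\frac{L^\Sigma(s,\sigma\times\sigma)}{\zeta_F^\Sigma(2s)}\int\!\!\int_{F_\Sigma^\times}|W_\vphi(\diag(t,1)\mathbf k)|^2|t|^{s-1}\,d^\times t\,d\mathbf k,
\]
with $\mathbf k$ in the maximal compact subgroup. Its residue at $s=1$ is a fixed multiple of $\|\vphi\|^2$. The first factor has residue $\gtrsim1$ and is $O_\eps(1)$ at $s=1+\eps$. At the finite places, $|t|\ll N^{O(1)}$ on the support. At infinity, multiplication by $t$ is effected by an element of the Lie algebra, which has norm $O(k)$ on such vectors. By H\"older's inequality the double integral therefore grows by at most $\cC^{O(\eps)}$ between $s=1$ and $s=1+\eps$.
\end{proof}

\subsection{The representations $\pi$}\label{secpi}
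We use Rogawski's description of the spectrum of $G$, including multiplicity one \cite{Rog}. Every discrete automorphic $\pi$ with $\pi_\infty\simeq D_{k,j}$ is cuspidal \cite{Wal}. No two entries of its Harish-Chandra parameter differ by $1$, so $\pi_E$ is an isobaric sum of distinct conjugate self-dual cuspidal representations. Hence $\pi$ is tempered at every place \cite{Car}.

Fix a factorable unit vector $\vphi'\in\pi'$ of minimal weight which is invariant under $K\cap G'(\A_f)$, and put $\cP(\vphi)=\int_{[G']}\vphi\overline{\vphi'}$. Let $\vphi=\otimes u_v\in\pi$ be a tensor product of unit vectors, spherical outside $\Sigma$. The Ichino--Ikeda formula (\cite{BPLZZ}, \cite[Theorem 1.1.6.1]{BPCZ}) gives
\begin{equation}\label{II}
|\cP(\vphi)|^2\asymp\frac{L_\pi}{A_\pi L(1,\pi',\Ad)}\prod_{v\in\Sigma}\int_{G'(\Q_v)}\ip{xu_v,u_v}\overline{\ip{x\vphi',\vphi'}}\,dx.
\end{equation}

Let $U$ be the upper unipotent subgroup of $G$ in the basis $e_1,e_0,e_{-1}$. Let $\psi$ be the standard additive character of $\A_E/E$, regarded as a character of $U$ through the entry $(1,2)$. Each tempered local packet has a unique generic member \cite{GRS}, and the global packet of $\pi$ contains a globally generic cuspidal representation $\pi^\gen$ \cite[\S1.3]{BPC}. It agrees with $\pi$ outside $\Sigma$ by the Casselman--Shalika formula, and at $N$ by Lemma \ref{lemN} below. Thus $\pi\mapsto\pi^\gen$ has fibres of bounded size on $\bigcup_\omega\cA(\omega)$. At infinity $\pi^\gen$ is the large discrete series $D^\gen_{k,j}$ with the same infinitesimal character as $D_{k,j}$.

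For $u\in\pi_v^\gen$, normalize the Whittaker function $W_u$ so that $|W_u(1)|^2$ is the regularized integral of $\ip{nu,u}\overline{\psi(n)}$ over $U(\Q_v)$. We use the formula conjectured in \cite{LM} and proved in \cite[\S1.3, case $m=0$]{BPC}. It states that for $\vphi=\otimes u_v\in\pi^\gen$, with unit spherical components outside $\Sigma$,
\begin{equation}\label{LM}
W_\vphi(x)=c_\pi\prod_{v\in\Sigma}W_{u_v}(x_v)\quad(x\in G(\Q_\Sigma)),\qquad|c_\pi|^2\asymp A_\pi^{-1}.
\end{equation}
Suppose that $\pi_v^\gen$ is a discrete series of formal degree $d$, and let $\pr$ be the projector onto its isotypic part in $L^2(U(\Q_v)\backslash G(\Q_v),\psi)$. The Whittaker--Plancherel formula \cite[\S2.14]{BP} gives
\begin{equation}\label{WP}
\sum_u|\ip{W,W_u}|^2=d^{-1}\|\pr W\|^2,
\end{equation}
where $u$ runs over an orthonormal basis of smooth vectors.

\subsection{The group $U(2,2)$}
Let $\widetilde V=V\perp Ee_*$ with $\ip{e_*,e_*}=-1$, and let $\tG=U(\widetilde V)\supset G$. Fix a good maximal compact subgroup $\tK$, standard at infinity and outside $S$. Let $P$ be the stabilizer of the Lagrangian $X_0=Ee_1+E(e_0+e_*)$. Its Levi quotient is $\GL_2(E)$.

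Every Lagrangian is spanned by an isotropic line of $V$ and a vector $v+e_*$ orthogonal to it, with $v\in V$ and $\ip{v,v}=1$. By Witt's theorem $G$ is therefore transitive on Lagrangians. This holds over $\Q$, over $\Q_v$ and modulo $N$. Moreover $G\cap P$ consists of the products $na(t)$ with $n\in U$ and $a(t)=\diag(t,1,\bar t^{-1})$, and it acts on $X_0$ through the mirabolic subgroup.

Let $I(\tau_v)$ be the representation unitarily induced from $P$, with $\tau_v$ in its Whittaker model and with the Kirillov norm. For $\phi\in I(\tau_v)$ put $W_\phi(x)=\phi(x)(1)$ for $x\in G(\Q_v)$. By the preceding paragraph, $\phi\mapsto W_\phi$ extends to a $G(\Q_v)$-equivariant isometry
\begin{equation}\label{GG}
\overline{I(\tau_v)}\simeq L^2(U(\Q_v)\backslash G(\Q_v),\psi).
\end{equation}
Let $\phi=\otimes\phi_v$ be spherical with $W_{\phi_v}(1)=1$ outside $\Sigma$, and let $\cE_\phi$ be its Eisenstein series at the centre $s=0$. For $\vphi\in\pi^\gen$ spherical outside $\Sigma$, the unfolding and the unramified computation of \cite{MS} (see also \cite{CW}) give
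\begin{equation}\label{zeta}
\Bigl|\int_{[G]}\cE_\phi\,\overline\vphi\,\Bigr|\asymp\frac{L_\pi}{L(1,\tau,\As)}\Bigl|\int_{U(\Q_\Sigma)\backslash G(\Q_\Sigma)}W_\phi\overline{W_\vphi}\,\Bigr|.
\end{equation}
In our application, for each $v\in\Sigma$ either $\pi_v^\gen$ is a discrete series or $W_{\phi_v}$ has compact support modulo $U$. The local integrals then converge absolutely for $\mathrm{Re}\,s\ge0$ and need no continuation.

\section{\bf Choice of Local Data}\label{seclocal}

\subsection{The place $N$}\label{secN}
Let $\cO$ be the ring of integers of $E_N$. Let $\cK_0$ and $\cK_1$ be the stabilizers in $G(\Q_N)$ of
\[
\Lambda_0=\cO e_1+\cO e_0+\cO e_{-1},\qquad\Lambda_1=N\cO e_1+\cO e_0+\cO e_{-1}.
\]
They fix adjacent vertices of the Bruhat--Tits tree. The Iwahori subgroup $I=\cK_0\cap\cK_1$ has index $N^3+1$ in $\cK_0$ and $N+1$ in $\cK_1$. The character $\chi=\omega_N$ extends to $\cK_1$ by $g\mapsto\chi(\ip{ge_0,e_0}\bmod N)$.

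The representation $\mathrm{Ind}_I^{\cK_0}\chi$ has two irreducible constituents. Their dimensions are $1$ and $N^3$ if $\chi=1$, and $N^2-N+1$ and $N(N^2-N+1)$ otherwise \cite{Enn}. Let $\rho_\chi$ be the smaller one. In a constituent of dimension $d$, Schur orthogonality shows that the matrix coefficient of the unit $(I,\chi)$-vector has absolute value
\begin{equation}\label{finitecoef}
\bigl((N^3+1-d)/(dN^3)\bigr)^{1/2}\quad\text{on }\cK_0\smallsetminus I.
\end{equation}

Let $\sfp$ and $\sfp_1$ be the projectors onto the $(I,\chi)$-vectors and the $(\cK_1,\chi)$-vectors. Let $\sfp_0$ be the projector onto the $(I,\chi)$-vectors of $\cK_0$-type $\rho_\chi$. As functions on the group they satisfy
\begin{equation}\label{psize}
|\sfp|=(N^3+1)1_I,\qquad|\sfp_1|\le N^21_{\cK_1},\qquad|\sfp_0|\le N^21_I+N1_{\cK_0}.
\end{equation}
The Hecke algebra of $(I,\chi)$ is generated by $\sfp_0$ and $\sfp_1$. Hence all unit $(I,\chi)$-vectors killed by both have the same matrix coefficient $\Theta_\chi$. We denote by $\St_\chi$ the irreducible representation that such a vector generates. The function $|\Theta_\chi|$ is multiplicative on reduced words in the two simple reflections $s_i\in\cK_i$. We have $|\Theta_\chi(s_1)|=N^{-1}$, and $|\Theta_\chi(s_0)|\le N^{-2}$ by \eqref{finitecoef}. So $\St_\chi$ is a discrete series, of formal degree at most $\vol(I)^{-1}=N^3+1$. The group $G'(\Q_N)$ has the same affine Weyl group, with both parameters equal to $N$, and therefore
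\begin{equation}\label{localperiod}
\int_{G'(\Q_N)}|\Theta_\chi|=\frac1{N+1}\sum_wN^{\ell(w)}|\Theta_\chi(w)|\ll\frac1N.
\end{equation}

\begin{lemma}\label{lemtree}
In a tempered unitary representation, let $\sfp_{\St}$ be the projector onto the $(I,\chi)$-vectors killed by $\sfp_0$ and $\sfp_1$. If $N\ge16$, then
\[
0\le\sfp-\sfp_{\St}\le2(\sfp_0+\sfp_1).
\]
Moreover, the average of $\vphi'$ over $\cK_1\cap G'(\Q_N)$ has norm at most $2N^{-1/2}$.
\end{lemma}

\begin{proof}
For the first assertion it suffices to prove $\|\sfp_0\sfp_1\|\le2N^{-1/2}$, and it suffices to do so in the regular representation. Let $\xi_i$ be in the image of $\sfp_i$. Then $|\xi_i|$ is a function on the edges of the tree. At a vertex of type $i$, each edge carries at most $1/(N+1)$ of the sum of $|\xi_i|^2$ over the edges at that vertex. For $i=0$ this is because $\dim\rho_\chi\le(N^3+1)/(N+1)$. Choose a root and assign each edge to its farther endpoint. This assignment is injective, so Cauchy--Schwarz gives $|\ip{\xi_0,\xi_1}|\le2N^{-1/2}\|\xi_0\|\|\xi_1\|$. The same argument on the tree of $G'$ proves the second assertion.
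\end{proof}

\begin{lemma}\label{lemN}
Let $N$ be large. There is a unit vector $\phi_N\in I(\tau_N)$, fixed by the principal congruence subgroup of level $N$, such that
\[
\|\pr_{\St_\chi}(g\phi_N)\|^2\gg N^{-1}\qquad\text{for all $\chi$ and all $g\in\tK_N$}.
\]
In particular $\St_\chi$ is generic.
\end{lemma}

\begin{proof}
Let $J\subset\tK_N$ be the stabilizer modulo $N$ of the Lagrangian spanned by $e_{-1}$ and $e_0+e_*$. We shall choose $\phi_N$ fixed by $J$. Since $\tK_N=\cK_0J$, we may then assume that $g=1$. The group $I^1=\cK_0\cap J$ is the subgroup of $I$ on which $\ip{ge_0,e_0}\equiv1$.

The image of $P\cap J$ in $\GL_2(\cO)$ is lower triangular modulo $N$, so it fixes the translate $\xi$ of the spherical vector by $\diag(N,1)$. Let $\phi_N$ be the $J$-invariant unit section supported on $PJ$ with $\phi_N(1)$ proportional to $\xi$. Its mass is shared equally by $N^3+N$ cosets in $\cK_0/I^1$, one for each Lagrangian meeting $X_0$ in a line modulo $N$. Of these, $N^3$ make up $U(\Z_N)I^1$. By temperedness, all but a proportion $O(N^{-2})$ of the mass of the Kirillov function of $\xi$ lies on $N^{-1}\cO^\times$. So, with $a=a(N^{-1})$, the restriction $W^\circ$ of $W_{\phi_N}$ to $UaI^1$ satisfies $\|W_{\phi_N}-W^\circ\|\ll N^{-1}$.

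The $N+1$ central translates of $UaI^1$ are disjoint. Hence $W_\chi=\sfp W^\circ$ is supported on $UaI$, and $\|W_\chi\|^2=\|W^\circ\|^2/(N+1)$. Since $U\cap\cK_1\subset I$, this support meets each coset $x\cK_1$ in at most one coset of $I$. This gives $\|\sfp_1W_\chi\|^2=\|W_\chi\|^2/(N+1)$. On $a\cK_0$, the function $W_\chi$ transforms on the left by a generic character of $U(\mathbb F_N)$. There are $N^2-1>\dim\rho_\chi$ such characters and they are all conjugate, so none occurs in $\rho_\chi$. Thus $\sfp_0W_\chi=0$.

The representation \eqref{GG} is tempered because $U$ is amenable. Lemma \ref{lemtree} now gives
\[
\|\sfp_{\St}W_{\phi_N}\|\ge\tfrac12\|W_\chi\|-O(N^{-1})\gg N^{-1/2}.\qedhere
\]
\end{proof}

\subsection{The archimedean place}
Let $\pr_j$ be the projector onto the $D^\gen_{k,j}$-isotypic part of \eqref{GG}.

\begin{lemma}\label{leminf}
There are a compact set $\Omega_\infty\subset\tG(\R)$, independent of $k$, and a $\tK_\infty$-finite unit vector $\phi_\infty\in I(\tau_\infty)$, with types of highest weight $O(k)$, such that
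\[
\int_{\Omega_\infty}\|\pr_j(g\phi_\infty)\|^2\,dg\gg k^{-1}\qquad(|j|<k/10).
\]
\end{lemma}

\begin{proof}
For bounded $k$, take any $\tK_\infty$-finite vector not killed by any $\pr_j$ and use continuity. So let $k$ be large. Choose an orthogonal basis $b_1,\dots,b_4$ of $\widetilde V_\R$ with norms $1,-1,1,-1$ and $b_4=e_*$, such that $\tK_\infty=U_+\times U_-$ with $U_+=U(b_1,b_3)$ and $U_-=U(b_2,b_4)$. In a unitary representation the matrix units satisfy $E_{ab}^*=(-1)^{a+b}E_{ba}$. Put $\Delta_n=\sum_{a,b\le n}E_{ab}E_{ba}$.

\emph{Step 1: the vector.} The representation $\tau_\infty$ contains the $U(2)$-type $(k-1,1-k)$. By Frobenius reciprocity, $I(\tau_\infty)$ contains the $\tK_\infty$-type of highest weight
\[
\mu=(\kappa-1,\ \kappa,\ -\kappa,\ 1-\kappa).
\]
Let $\phi=\phi_\infty$ be a unit highest weight vector, so that $E_{13}\phi=E_{24}\phi=0$. The infinitesimal character is $\frac{k-1}2(1,1,-1,-1)$, so $\Delta_4$ acts by $(k-1)^2-5$. The commutation relations give
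\[
\ip{\Delta_4\phi,\phi}=|\mu|^2-\mu_1+\mu_2-\mu_3+\mu_4-2\sum_{ab\in\{21,41,32,43\}}\|E_{ab}\phi\|^2.
\]
As $|\mu|^2=(k-1)^2+1$, the last sum equals $4$. We also have $\|E_{12}\phi\|^2=\|E_{21}\phi\|^2-1$ and $\|E_{34}\phi\|^2=\|E_{43}\phi\|^2-1$.

\emph{Step 2: restriction to $G$.} Let $v$ be a unit vector of weight $(\kappa-1,j+1,-\kappa,-j)$ in the $U_-$-span of $\phi$. On this span the quadratic form $\sum_{b=2,4}(\|E_{b1}v\|^2+\|E_{3b}v\|^2)$ is $U_-$-invariant, hence a multiple of $\|v\|^2$. So $\|E_{21}v\|^2+\|E_{32}v\|^2\le4$.

In a unitary representation of $G(\R)$, a unit vector $v'$ of weight $\nu'$ killed by $E_{13}$ satisfies
\begin{equation}\label{casimir}
\ip{\Delta_3v',v'}=|\nu'|^2-2\|E_{21}v'\|^2-2\|E_{32}v'\|^2.
\end{equation}
Put $\nu=(\kappa-1,j+1,-\kappa)$, the lowest type of $D_{k,j}^\gen$. By Schmid's characterization \cite[Theorem 1.3]{Sch}, any other irreducible representation containing the type $\nu$ also contains $\nu-\alpha$ for some $\alpha\in\{(1,-1,0),(0,1,-1),(1,0,-1)\}$. If it is unitary, \eqref{casimir} shows that $|\nu|^2-\Delta_3\ge|\nu|^2-|\nu-\alpha|^2\gg k$ on it. On $D^\gen_{k,j}$ we have $|\nu|^2-\Delta_3\geq0$. Since $\ip{(|\nu|^2-\Delta_3)v,v}\le8$, we obtain $\|\pr_jv\|^2=1-O(1/k)$.

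Let $\mathsf q_j$ be the projector onto the eigenspace $E_{44}=-j$. The centre of $\tG$ acts trivially, so $\pr_j\le\mathsf q_j$. For $u\in U_-$ the quantity $r=|\ip{ub_4,b_4}|^2$ is uniformly distributed on $[0,1]$, and
\[
\|\mathsf q_ju\phi\|^2=\binom{k-1}{\kappa+j}r^{\kappa+j}(1-r)^{\kappa-j-1}.
\]
Euler's beta integral then gives
\begin{equation}\label{beta}
\int_{U_-}r(1-r)\|\pr_j(u\phi)\|^2\,du\gg k^{-1}.
\end{equation}

\emph{Step 3: the non-compact directions.} Let $L=U(b_1,b_2)\times U(b_3,b_4)$ and let $\theta(l_1,l_2)=(\det l_1/\det l_2)^\kappa$. By Step 1,
\[
\|(X-d\theta(X))\phi\|\ll\|X\|\qquad(X\in\mathrm{Lie}(L)_{\mathbb C}).
\]
Let $l=\exp X$ with $X\in\mathrm{Lie}(L)$ and $\|X\|\le c_1\le 1$, and put $\phi'=l\phi-\theta(l)\phi$. Integrating the inequality gives $\|\phi'\|\ll c_1$. Applying it to $E_{22}-E_{44}$ and to its conjugate by $l^{-1}$ gives $\|(E_{22}-E_{44}-k)\phi'\|\ll1$. Hence the part of $\phi'$ in $U_-$-types of dimension at most $k/2$ has norm $O(1/k)$. On a type of dimension $d$, the average of $u^{-1}\mathsf q_ju$ is $0$ or $1/d$. Therefore
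\[
\int_{U_-}\|\pr_j(u\phi')\|^2\,du\ll c_1^2k^{-1}+k^{-2}.
\]
For a small fixed $c_1$, it follows that \eqref{beta} holds with $l\phi$ in place of $\phi$.

\emph{Step 4: the measure.} Identify $G(\R)\backslash\tG(\R)$ with the hyperboloid $\ip{x,x}=-1$ by $g\mapsto g^{-1}b_4$. The two halves of $(ul)^{-1}b_4$ have norms $-(1-r)$ and $-r$. On the negative cone of $\mathbb C^{1,1}$, Lebesgue measure is $\rho\,d\rho$ times Haar measure on $U(1,1)$, where $-\rho$ is the norm. So $r(1-r)\,du\,dl$ pushes forward to a multiple of the invariant measure on an open subset of the hyperboloid. The function $\|\pr_j(g\phi)\|^2$ is left $G(\R)$-invariant. Integrating the conclusion of Step 3 over $l$ proves the lemma for a fixed compact neighbourhood $\Omega_\infty$ of the set of products $ul$.
\end{proof}

\subsection{The places in $S$}

\begin{lemma}\label{lemS}
Let $p\in S$. There are a fixed compact open subgroup $\Omega_p\subset\tG(\Q_p)$ and an $\Omega_p$-invariant unit vector $\phi_p$, with $W_{\phi_p}$ compactly supported modulo $U$, such that $\sum_u|\ip{W_{\phi_p},W_u}|^2\gg1$. Here $u$ runs over an orthonormal basis of $\pi^\gen_p$, for any $\pi\in\bigcup_\omega\cA(\omega)$.
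\end{lemma}

\begin{proof}
The representations $\pi_p^\gen$ are the generic constituents of the members of finitely many compact families of representations unitarily induced from discrete series. On such a family the normalized Whittaker functional is the Jacquet integral \cite[\S2]{LM}, which is non-zero and continuous in the parameter. By compactness there is a fixed compact open $J\subset G(\Q_p)$ such that each $\pi_p^\gen$ has a $J$-fixed unit vector with $|W_u(1)|\gg1$.

Take for $W_{\phi_p}$ the normalized right $J$-invariant function supported on $UJ$. The corresponding section is locally constant, and takes values in $C_c^\infty(E_p^\times)$ on $G(\Q_p)$. A given function in $C_c^\infty(E_p^\times)$ has level bounded in terms of the conductor of $\tau_p$, by the local functional equation. So $\phi_p$ has bounded level.
\end{proof}

\section{\bf Twisted Moments of Bessel Periods}\label{secfirst}

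Fix $\omega\in\cX$. For $\pi\in\cA(\omega)$ put $w(\pi)=\sum_\vphi|\cP(\vphi)|^2$, where $\vphi$ runs over an orthonormal basis of $v_j\otimes\sfp\pi_N\otimes\bigotimes_{p\neq N}\pi_p^{K_p}$. This space has bounded dimension. In \eqref{II}, the archimedean integral is $\int_{G'(\R)}|g_{33}|^{-2k}dg\asymp1/k$, and the integral at $N$ is $O(1/N)$ by \eqref{localperiod}. The integrals at $S$ are bounded, by the standard estimate for tempered matrix coefficients \cite{CHH} and the convergence proved in \cite{Har}. Thus
\begin{equation}\label{wL}
w(\pi)\lesssim\frac{L_\pi}{\cC A_\pi}.
\end{equation}
For a split prime $q\notin S$, let $\lambda_\pi(q)$ be the sum of the Satake parameters of $\pi_q$, so that $|\lambda_\pi(q)|\le3$.

\begin{prop}\label{propfirst}
Put $\epsilon_N=1/N$ for $N>1$, and $\epsilon_1=0$. There is $\mathfrak m\asymp\cC^2$ such that, for all large split primes $q$,
\begin{align*}
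\sum_{\pi\in\cA(\omega)}w(\pi)&=\mathfrak m\bigl(1+O(\epsilon_N+\cC^{-1/2})\bigr),\\
\sum_{\pi\in\cA(\omega)}w(\pi)|\lambda_\pi(q)|^2&=\mathfrak m\bigl(1+O(\epsilon_N+q^{-1}+q^{O(1)}\cC^{-1/2})\bigr).
\end{align*}
\end{prop}

\begin{proof}
Let $f_\infty$ be the formal degree times the conjugate of \eqref{coef}. It is integrable because $\kappa-j>4$. Let $f_N$ be one of $\sfp,\sfp_0,\sfp_1$, and let $f_p=1_{K_p}/\vol(K_p)$ at the other primes. For the twisted sum, replace $f_q$ by
\[
q^{-2}1_{K_q\diag(q,1,q^{-1})K_q}+(1+q^{-1}+q^{-2})1_{K_q},
\]
which has eigenvalue $|\lambda_\pi(q)|^2$. Normalize $\vol[Z]=1$ and put
\[
J(f)=\int_{[G']}\int_{[G']}\int_{[Z]}\sum_{\gamma\in G(\Q)}f(zx^{-1}\gamma x')\,\omega(z)\,\overline{\vphi'(x)}\vphi'(x')\,dz\,dx\,dx'.
\]
The estimates below show that this converges absolutely. Spectrally, $J(f)$ is the finite sum $\sum_\vphi\cP(\pi(f)\vphi)\overline{\cP(\vphi)}$ over orthonormal bases of the cuspidal $\pi$ with central character $\omega$ and $\pi_\infty\simeq D_{k,j}$.

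\emph{The identity term.} The elements $\gamma\in Z(\Q)G'(\Q)$ contribute
\[
\int_{Z(\A)}\int_{G'(\A)}f(zx)\,\omega(z)\ip{x\vphi',\vphi'}\,dx\,dz,
\]
which is a product of local terms. The archimedean term is $\asymp k^2$. If $zx\in K_p$, then $z$ is an eigenvalue of $zx$, so $z$ and $x$ both lie in $K_p$. Hence the primes with $f_p=1_{K_p}/\vol(K_p)$ contribute a positive constant. In the twisted case the term at $q$ is $1+O(1/q)$, because the three double cosets of $\GL_2(\Q_q)$ that arise have eigenvalue $O(q)$ on $\vphi'$.

At $N$ the term is $N^2-N+1$ for $\sfp$. It is $O(N)$ for $\sfp_0$ by \eqref{psize}, and $O(N)$ for $\sfp_1$ by the last assertion of Lemma \ref{lemtree}. Let $\mathfrak m$ be the untwisted identity term with $f_N=\sfp$.

\emph{The other terms.} The map $\gamma\mapsto\gamma e_0$ identifies $G/G'$ with the set of unit vectors. Put $\Phi(ge_0)=\int_{G'(\A)}|f(gx')|\,dx'$. Since $|f(g)|=|f(g^{-1})|$ and $2|\vphi'(x)\vphi'(x')|\le|\vphi'(x)|^2+|\vphi'(x')|^2$, the remaining $\gamma$ contribute at most
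\begin{equation}\label{schur}
\int_{[G']}|\vphi'(x)|^2\int_{[Z]}\sum_{\ip{v,v}=1,\ v\notin Ee_0}\Phi(zx^{-1}v)\,dz\,dx.
\end{equation}
Write $v'$ for the component of $v$ in $V'$.

At infinity let $v=ge_0$ have coordinates $(v_1,v_2,v_3)$, and put $\|v'\|^2=|v_1|^2+|v_3|^2$. The projection to $V'$ of the image under $g^{-1}$ of the negative basis vector has norm $-1-|v_3|^2$. Since $\int_{G'(\R)}|g_{33}|^{-k}dg\asymp1/k$, we get
\[
\Phi_\infty(v)\asymp k^2|v_2|^{\kappa+j}(1+|v_3|^2)^{-\kappa}\le k^2(1+\|v'\|^2)^{-(\kappa-|j|)/2}.
\]
The inequality follows from $|v_2|^2=1+|v_3|^2-|v_1|^2$, which implies both $|v_2|^2\le1+|v_3|^2$ and $|v_2|^2(1+\|v'\|^2)\le(1+|v_3|^2)^2$.

At $N$, \eqref{psize} gives $\Phi_N\ll N^21_{\Lambda_1}+N1_{\Lambda_0}$. We may average this over $\cK_0\cap G'$, which fixes $\vphi'$ and is transitive on the $N+1$ isotropic lines of $V'$ modulo $N$. The average is supported on $\Lambda_0$ and is $\ll N+N^21_{v'\equiv0\,(N)}$. At $q$, the function $\Phi_q$ is $O(q^{O(1)})$ and is supported on vectors with denominator $q$.

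Let $x$ have height $y\gg1$ in a Siegel set, and let $z$ lie in a fixed compact set. For $v'=ae_1+be_{-1}$ we have $\|x_\infty^{-1}v'\|^2=|a-\xi b|^2/y+y|b|^2$ for some $\xi$. By the divisor bound, each $v'$ comes from $\ll q(1+\|x_\infty^{-1}v'\|^2)^{1/10}$ vectors $v$. Put $r=(\kappa-|j|)/4-1/20$, so that $r\ge6/5$ and $r\gg k$. Comparison with an integral gives, for $s>0$,
\[
\sum_{(a,b)\in(s\cO_E)^2\smallsetminus0}\bigl(1+|a-\xi b|^2/y\bigr)^{-r}\bigl(1+y|b|^2\bigr)^{-r}\ll\frac yk\,(s^{-2}+s^{-4}).
\]
Use this with $s\asymp1/q$ and with $s\asymp N/q$, taking $q=1$ in the untwisted case. By Lemma \ref{lemGL2}, \eqref{schur} is
\[
\ll q^{O(1)}kN\int_{[G']}y|\vphi'|^2\lesssim q^{O(1)}\cC.
\]

\emph{Conclusion.} This evaluates $J(f)$ for $f_N=\sfp$. By Lemma \ref{lemtree} and $|\lambda_\pi(q)|\le3$, the representations with $\pi_N\not\simeq\St_\chi$ contribute at most $18$ times the sum of the untwisted $J(f)$ for $f_N=\sfp_0$ and $f_N=\sfp_1$. That sum is $O(\mathfrak m/N+\cC^{1+\eps})$.
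\end{proof}

\section{\bf The Spectral Side}\label{secspec}

Let $\phi$ have the local components chosen in \S\ref{seclocal}, and put $\cE=\cE_\phi$. The global norm satisfies $\|\phi\|^2\asymp L(1,\tau,\Ad)\lesssim1$. Let
\[
\Omega=\Omega_\infty\times\prod_{p\in S}\Omega_p\times\prod_{p\notin S}\tK_p.
\]
This compact set does not depend on $k$ or $N$. Define a function on $[\tG]$ by
\[
\vartheta(g)=|\{v\in\widetilde V:\ \ip{v,v}=-1,\ g^{-1}v\in\Omega^{-1}e_*\}|.
\]

\begin{prop}\label{propspec}
We have
\[
\sum_{\omega\in\cX}\sum_{\pi\in\cA(\omega)}\frac{L_\pi^2}{A_\pi}\lesssim\cC^4\int_{[\tG]}\vartheta\,|\cE|^2.
\]
\end{prop}

\begin{proof}
Apply \eqref{zeta} to $g\phi$ for $g\in\Omega$, and insert \eqref{LM}. Use \eqref{WP} at $\infty$ and at $N$, where the formal degrees are $O(k^3)$ and $O(N^3)$. Lemmas \ref{lemN}, \ref{leminf} and \ref{lemS} then give
\[
\int_\Omega\sum_\vphi\Bigl|\int_{[G]}\cE(xg)\overline{\vphi(x)}\,dx\Bigr|^2dg\gtrsim\frac{L_\pi^2}{A_\pi}\cdot\frac1{k^4}\cdot\frac1{N^4},
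\]
where $\vphi$ runs over an orthonormal basis of $\pi^\gen$. By Bessel's inequality, the sum of the left side over $\omega$ and $\pi$ is
\[
\ll\int_\Omega\int_{[G]}|\cE(xg)|^2dx\,dg=\int_{[\tG]}|\cE(g)|^2\sum_{\gamma\in G(\Q)\backslash\tG(\Q)}\vol\{x\in G(\A):x^{-1}\gamma g\in\Omega\}\,dg.
\]
Each volume is $O(1)$, and vanishes unless $v=\gamma^{-1}e_*$ is counted by $\vartheta(g)$.
\end{proof}

Theorem \ref{thmC} therefore follows from the next statement, which is proved in \S\ref{secgeo}.

\begin{prop}\label{propgeo}
We have $\int_{[\tG]}\vartheta\,|\cE|^2\lesssim1$.
\end{prop}

\section{\bf The Geometric Side}\label{secgeo}

\subsection{Heights}
Let $P_1$ be the stabilizer of $Ee_1$ in $\tG$, and let $B=P\cap P_1$. Write $U_P,U_1,U_B$ for the unipotent radicals of $P,P_1,B$. The group $U_1$ is a Heisenberg group, and the characters of $[U_P]$ are indexed by Hermitian forms $T$ on $X_0$. Put $\bX_P=P(\Q)\backslash\tG(\A)$, and define $\bX_{P_1}$ and $\bX_B$ in the same way. Constant terms are denoted by $\cG_P$ and $\cG_{P_1}$.

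Suppose that the torus part of $g$ in the Iwasawa decomposition acts on $e_1$ and $e_0+e_*$ by $t_1$ and $t_2$. We put
\begin{gather*}
y_i=|t_i|_E,\qquad H=y_1y_2,\qquad u=y_1/y_2,\\
h(g)=\max_{\gamma\in P_1(\Q)}y_2(\gamma g),\qquad y(g)=\max_{\gamma\in\tG(\Q)}y_1(\gamma g).
\end{gather*}
We call $y_1(\gamma g)$ the height of the line $\gamma^{-1}Ee_1$, and $H(\gamma g)$ the height of the Lagrangian $\gamma^{-1}X_0$. Reduction theory gives the following facts, for a large constant $c\geq1$.
\begin{itemize}
\item[--] One has $h\gg1$. The set $\cD=\{g\in\bX_{P_1}:h\le cy_1\}$ maps onto $[\tG]$ with fibres of bounded size, and $y\asymp y_1$ on $\cD$.
\item[--] On $\cD$, a Lagrangian not containing $e_1$ has height $O(1)$. Those containing $e_1$ correspond to the cusps of $U(1,1)$. They have height at most $cy_1^2$, and $O(1+y_1/Y)$ of them have height at least $Y$.
\end{itemize}

On $\cD$ we also have
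\begin{equation}\label{theta}
\vartheta\ll y_11_{h\ll1}.
\end{equation}
Indeed, take $g$ in a Siegel set. If $y_2$ is large, a vector counted by $\vartheta$ must lie in $X_0$, and so cannot have norm $-1$. If $y_2\asymp1$, there are $O(y_1)$ choices for its $e_1$-coordinate and $O(1)$ for the others.

For a function $\cG$ on $[\tG]$ put $\|\cG\|_*^2=\int_{[\tG]}y|\cG|^2$. For $t$ larger than a constant, the count of Lagrangians gives
\begin{equation}\label{siegel}
\int_{\bX_P,\,H\ge t^2}|\cG|^2\ll\int_{[\tG],\,y\gg t}\Bigl(1+\frac y{t^2}\Bigr)|\cG|^2,\qquad\int_{\bX_P,\,H\ge t^2}H^{1/2}|\cG|^2\ll\|\cG\|_*^2.
\end{equation}

\begin{lemma}\label{lemwhit}
Let $t\geq 1$, and suppose that $\cG_P=0$ for $H\ge t^2$. Let $\cG_\sigma$ be the Fourier coefficient of $\cG$ at a generic character $\sigma$ of $[U_B]$. Then
\[
\int_{\bX_B,\,y_1\ge t}\sum_\sigma|\cG_\sigma|^2\ll\int_{[\tG],\,y\ge t}|\cG|^2+\frac1t\int_{\bX_P,\,H\ge t^2}H^{1/2}|\cG|^2.
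\]
\end{lemma}

\begin{proof}
Let $\cG_0$ be the constant term of $\cG$ along the centre of $U_1$. By Bessel's inequality, first along $U_B/U_1$ and then along $U_1$, the left side is at most $\int_{\bX_{P_1},\,y_1\ge t}|\cG_0|^2$. Since $h\gg1$, this is at most
\[
\int_{\bX_B,\ y_1\ge t,\ y_2\gg1}\ \sum_{T(e_1)=0}|\cG_T|^2.
\]
The part with $H<t^2$ lies in a Siegel set and gives the first term.

In the other part $T\neq0$. Folding it to $\bX_P$ weights $|\cG_T|^2$ by at most the number of $T$-isotropic lines in $X_0$ of height at least $t$. By the product formula, two such lines are at spherical distance $\gg tH^{-1/2}$ in $\mathbb P^1(\mathbb C)$. The $T$-isotropic lines lie on a circle, so there are $O(H^{1/2}/t)$ of them.
\end{proof}

\subsection{The truncated Eisenstein series}
By homogeneity we may now assume that $\|\phi\|=1$. For a function $b$ on $\R_{>0}$ vanishing near $0$, put
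\[
\Theta_b(g)=\sum_{\gamma\in P(\Q)\backslash\tG(\Q)}b(H(\gamma g))\,\cE_P(\gamma g).
\]
Let $\beta(H)$ be a fixed smooth non-decreasing function of $H/Q^3$, equal to $0$ for $H\le Q^3$ and to $1$ for $H\ge2Q^3$. Define
\[
\cF=\cE-\Theta_\beta.
\]
For $q\in\cQ$, identify $\tG(\Q_q)$ with $\GL_4(\Q_q)$ so that $B$ is upper triangular. Let $T_q$ be $q^{-2}$ times the Hecke operator of $\diag(q,q,1,1)$. If $\pi_{1,q}$ has Satake parameters $\alpha^{\pm1}$, then $\cE$ has parameters $\alpha,\alpha^{-1},\alpha,\alpha^{-1}$. Hence
\begin{equation}\label{eigen}
T_q\cE=\mu_q\cE,\qquad\mu_q=2+(\alpha+\alpha^{-1})^2\ge2.
\end{equation}
Put $\cR_q=(T_q-\mu_q)\cF$.

\begin{lemma}\label{lemtrunc}
The following statements hold.
\begin{enumerate}
\item[(i)] $\cF_{P_1}=0$, and $\cF_P=0$ for $H\ge2Q^3$. Also $(\cR_q)_P=0$ for $H\ge Q^6$.
\item[(ii)] $\int_{[\tG]}|\cF|^2\lesssim1$ and $\int_{\bX_P}|\cF_P|^2\lesssim1$.
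\item[(iii)] $\int_{[\tG]}y^2(|\cF|^2+|X\cF|^2)\ll\cC^{O(1)}$ for each fixed $X\in\mathrm{Lie}\,\tG(\R)$.
\item[(iv)] $\int_{[\tG]}\vartheta|\Theta_\beta|^2\lesssim1$ and $\|\cR_q\|_*^2\ll Q^3$.
\item[(v)] $\int_{\bX_B,\,y_1\ge t}|\cF_P|^2\lesssim1/t$ for $t\ge Q^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Satake transform to the Levi subgroup of $P$ shows that $\cR_q=-\Theta_{b_q}$, where
\[
b_q(H)=\beta(q^2H)-2\beta(H)+\beta(q^{-2}H).
\]
This function is bounded and supported in $[Q/4,8Q^5]$. The assertions follow from the constant term formula for cuspidal data \cite[II.1.7]{MW}. The intertwining term in that formula is supported on $H\ll1$.

(ii) Up to a constant of modulus one, the intertwining operator is
\[
M(s)=\frac{\Lambda(1-2s,\tau,\As)}{\Lambda(1+2s,\tau,\As)}\bigotimes_v\mathcal N_v(s).
\]
The normalized operators $\mathcal N_v(s)$ are holomorphic for $\mathrm{Re}\,s\ge0$, unitary on the imaginary axis, and fix spherical vectors \cite{Art89,Sha}. So $M(s)$ is holomorphic for $\mathrm{Re}\,s\ge0$.

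We claim that $\|M'(0)\phi\|\lesssim1$. The scalar factor has derivative $\lesssim1$. At $p\in S$ the derivative is bounded, because $\tau_p$ lies in a compact family and $\phi_p$ has bounded level. At $\infty$ and $N$, the representation $\tau_v$ is a unitary principal series, and $\mathcal N_v$ is a product of three normalized operators for groups $\mathrm{SL}_2$. At infinity, their eigenvalues on the types that occur are products of factors $(n-z)/(n+z)$. Here $n$ runs over $O(k)$ distinct positive elements of $\frac12\Z$, and $z$ is a fixed multiple of $s$. At $N$, the eigenvalues are $1$ and, up to sign, $(1-nz)/(n-z)$. Here $n\in\{N,N^2\}$, and $z$ is $N^{-2s}$ or $N^{-4s}$ times a number of modulus one. In both cases the derivative is $O(\log\cC)$, which proves the claim.

The function $\cF$ is an average of Arthur's truncations $\Lambda^T\cE$ with $T\ll\log\cC$. The Maass--Selberg relation \cite{Art80} at $s=0$ gives $\|\Lambda^T\cE\|^2\ll T+\|M'(0)\phi\|$, and this proves the first bound. Since $M(s)$ has no pole in $\mathrm{Re}\,s\geq0$, the inner product formula \cite[II.2.1]{MW} shows that forming pseudo-Eisenstein series attached to $\tau$ is a bounded map from $L^2(\bX_P)$ to $L^2([\tG])$. Its adjoint is the constant term, which gives the second bound.

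(iii) A derivative of $\cF$ is the analogue of $\cF$ for a derivative of $\phi$, plus pseudo-Eisenstein series with data supported in $Q^3\le H\le2Q^3$. By the proof of (ii), each fixed derivative has $L^2$-norm $\cC^{O(1)}$. On the part of a Siegel set with $H\ge2Q^3$, both constant terms vanish, and one of $y_2$ and $(y_1/y_2)^{1/2}$ is at least $y_1^{1/3}$. The Poincar\'e inequality on $[U_P]$ or $[U_1]$, respectively, then gains a factor $N^{O(1)}y_1^{-1/3}$ for each derivative. Three derivatives suffice.

(iv) Let $\Phi$ be a function on $\bX_P$ whose restriction to each level set of $H$ lies in $I(\tau)$ and has the $\tK$-types of $\phi$. Lemma \ref{lemGL2} gives
\begin{equation}\label{GL2cusp}
\int_{\bX_B}u^{1+\eps}|\Phi|^2\ll\cC^{O(\eps)}\int_{\bX_P}|\Phi|^2.
\end{equation}
For $\Phi=b(H)\cE_P$, the integral on the right is $\ll\int|b(H)|^2dH/H$.

Let $b$ be $\beta$ or $b_q$. On $\cD$, only Lagrangians containing $e_1$ contribute to $\Theta_b$. Their terms are orthogonal on $[U_1]$, because by cuspidality they involve disjoint sets of non-trivial characters. So we may unfold $|\Theta_b|^2$ to $|b(H)\cE_P|^2$ on $\bX_B$. For $b=\beta$, \eqref{theta} restricts us to $y_2\ll1$, where $y_1\ll u^{1+\eps}H^{-\eps}$. For $b=b_q$ we have $u\gg1$, and $y_1=(Hu)^{1/2}\ll Q^{5/2}u^{1+\eps}$. Both bounds now follow from \eqref{GL2cusp}.

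(v) On the support we have $u=y_1^2/H\ge t/2$. Apply \eqref{GL2cusp} to $\cF_P$ and use (ii).
\end{proof}

\subsection{The Hecke relation}
We consider three kinds of frequencies $\sigma$.
\begin{enumerate}
\item[(a)] On $[U_1]$: a non-trivial character $m$ of the centre, or a character indexed by a vector $\xi\in Ee_0+Ee_*$ with $\ip{\xi,\xi}\neq0$.
\item[(b)] On $[U_P]$: a character $T$ with $\det T\ne0$.
\item[(c)] On $[U_B]$: a generic character, with simple root coordinates $\nu\in E^\times$ and $m'\in\Q^\times$.
\end{enumerate}
Let $|\cG_\sigma(g)|$ be the $L^2$-norm of the $\sigma$-component of $n\mapsto\cG(ng)$. For a subset $\cY$ of $\bX_{P_1}$, $\bX_P$ or $\bX_B$, respectively, put
\[
\mathsf M(\cY,\cG)=\int_\cY\sum_\sigma|\cG_\sigma|^2.
\]
We use the following pairs of regions. In case (a),
\[
\cY=\{y_1\ge t,\ h\le cy_1/4Q^2\},\qquad\cY'=\cD\cap\{y_1\ge t/2Q\}.
\]
In cases (b) and (c),
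\[
\cY=\{H\ge t^2\},\qquad\cY'=\{H\ge(t/2Q)^2\}.
\]
In case (c) we also allow $\cY=\{y_1\ge t\}$ and $\cY'=\{y_1\ge t/2Q\}$. By \eqref{siegel} and Lemmas \ref{lemwhit} and \ref{lemtrunc}(i), in every case
\begin{equation}\label{trivial}
\mathsf M(\cY,\cG)\ll\|\cG\|_*^2/t\qquad\text{for }t\ge Q^3\text{ and }\cG\in\{\cF,X\cF,\cR_q\}.
\end{equation}

\begin{lemma}\label{lemhecke}
For $2Q^4\le t\le\cC^{O(1)}$ and each of these pairs of regions,
\[
\mathsf M(\cY,\cF)\ll\frac{\log Q}Q\,\mathsf M(\cY',\cF)+\frac{Q^3}t.
\]
\end{lemma}

\begin{proof}
Transport $\sigma$ at each place by the Levi part of $g$. Let $\fd=\fd(\sigma,g)$ be the positive rational number, prime to $\Sigma$, whose valuation at each $p\notin\Sigma$ is that of the transported invariant $m$, $\ip{\xi,\xi}$, $\det T$ or $\nu\bar\nu m'$. If $\cF_\sigma(g)\ne0$, the transported frequency is integral outside $\Sigma$ and has denominator $O(N^{O(1)})$. In particular $\fd$ is then an integer. By the product formula, on $\cY$ some archimedean coordinate of the transported frequency is $\gg\fd^{1/4}N^{-O(1)}$. Differentiating once and using \eqref{trivial} and Lemma \ref{lemtrunc}(iii), we see that the terms with $\fd>\cC^A$ contribute $O(1/t)$, for a large constant $A$.

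We shall prove, for each $q\in\cQ$, that
\begin{equation}\label{oneprime}
\int_\cY\sum_{\fd\le\cC^A,\ q\nmid\fd}|\cF_\sigma|^2\ll\int_{\cY'}\sum_{\fd\le4Q^2\cC^A,\ q\mid\fd}|\cF_\sigma|^2+\mathsf M(\cY,\cR_q).
\end{equation}
An integer of size $\cC^{O(1)}$ has $O(1)$ prime factors in $\cQ$, and $|\cQ|\gg Q/\log Q$. So the lemma follows by averaging \eqref{oneprime} over $q$ and using \eqref{trivial} and Lemma \ref{lemtrunc}(iv).

To prove \eqref{oneprime}, write $\mu_q\cF=T_q\cF-\cR_q$ and take $g_q$ in the relevant parabolic subgroup. Suppose that the frequency is integral and $q\nmid\fd$. We split $T_q\cF$ into two parts. The first preserves $\cY$ and $\fd$, and has operator norm at most $3/2$. By \eqref{eigen} it can be absorbed in the left side. The second is bounded by the first term on the right of \eqref{oneprime}. Put $d=\diag(q,q,1,1)$.

\emph{Case (c).} All three simple root coordinates at $q$ are units. Of the six permutations of $d$, only $d$ keeps them integral. So $(T_q\cF)_\sigma(g)=q^2\cF_\sigma(gd)$. The map $g\mapsto gd$ multiplies the measure by $q^4$, sends $\cY$ into $\cY'$, and multiplies $\fd$ by $q$.

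\emph{Case (b).} Let $m_0,\dots,m_q$ be coset representatives for the Hecke operator $\diag(q,1)$ of $\GL_2$. Then
\[
(T_q\cF)_T(g)=q^2\cF_T(gd)+q^{-1}\sum_{i,i'}\cF_T(g\diag(m_i,m_{i'}))+q^{-2}\cF_T(g\diag(1,1,q,q)).
\]
The transported frequency is a matrix $T\in\GL_2(\Z_q)$. The last term vanishes, since its frequency is $T/q$. In the middle sum the frequency is $m_{i'}^{-1}Tm_i$. It is integral for exactly $q+1$ pairs, and is then again in $\GL_2(\Z_q)$. The inverse correspondence also has degree $q+1$, and $H$ and the measure are unchanged. So the middle operator has norm at most $1+1/q$. The first term is treated as in case (c).

\emph{Case (a).} Let $F_g\in L^2([U_1])$ be the $\sigma$-component of $n\mapsto\cF(ng)$. On the $\sigma$-component, let $\Pi_g$ be the projector onto the vectors right invariant under $g_qU_1(\Z_q)g_q^{-1}$. Thus $F_g=\Pi_gF_g$. Put
\begin{gather*}
d_i=\diag(q,m_i,1),\qquad d_i^*=\diag(1,m_i,q),\\
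d'=\diag(q,1,1,q),\qquad d''=\diag(1,q,q,1).
\end{gather*}
The numbers of Hecke cosets lying over $d_i,d',d'',d_i^*$ are $q^3,q^2,q^2,1$. So the $\sigma$-component of $T_q\cF$ is
\begin{equation}\label{klingen}
q\sum_i\Pi_gF_{gd_i}+\Pi_gF_{gd'}+\Pi_gF_{gd''}+q^{-2}\sum_iF_{gd_i^*}.
\end{equation}
These four kinds of translation multiply $\fd$ by $q,1,1,q^{-1}$. In particular the last sum vanishes. We claim that
\begin{equation}\label{angles}
\|\Pi_g\Pi_{gd'}\|,\ \|\Pi_g\Pi_{gd''}\|\le\frac1q\quad\text{if }q\nmid\fd,\qquad\Bigl\|\sum_i\Pi_{gd_i^*}\Bigr\|\le2\quad\text{if }q\,\|\,\fd.
\end{equation}

Suppose first that $\sigma$ is a character. Its transport is a pair formed by a column $\xi_1$ and a row $\xi_2$, with invariant $\xi_2\xi_1$, and we may assume that both are integral. If $q\nmid\fd$, both are primitive, and each of $d',d''$ divides one of them by $q$. So the two products vanish. If $q\,\|\,\fd$, at least one of them is primitive. Then $(m_i^{-1}\xi_1,q^{-1}\xi_2m_i)$ is integral for at most one $i$.

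Suppose next that $\sigma$ is a central character. The $\sigma$-component is then a multiple of the Heisenberg representation of $U_1(\Q_q)$. In that representation the projectors in \eqref{angles} have rank one and correspond to self-dual lattices in $\Q_q^4$. The product of the projectors of two such lattices $\Lambda,\Lambda'$ has norm at most $[\Lambda:\Lambda\cap\Lambda']^{-1/2}$. This index is $q^2$ for the pairs $(g,gd')$ and $(g,gd'')$, and for $(gd_i^*,gd_{i'}^*)$ with $i\ne i'$. The Gram matrix of the $q+1$ lines therefore has norm at most $1+q\cdot q^{-1}=2$. This proves \eqref{angles}.

The translations by $d'$ and $d''$ preserve $y_1$, $h$ and the measure. So the two middle terms of \eqref{klingen} form an operator of norm at most $2/q$. Translation by $d_i$ multiplies the measure by $q^3$, divides $y_1$ by $q$, and multiplies $h$ by at most $q$. Hence it sends $\cY$ into $\cY'$. Up to the centre, the inverse correspondence is given by the $d_i^*$. With the ranges of $\fd$ as in \eqref{oneprime}, Cauchy--Schwarz and \eqref{angles} give
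\[
\int_\cY\sum_\sigma\Bigl\|q\sum_i\Pi_gF_{gd_i}\Bigr\|^2\le\frac{q+1}q\int_{\cY'}\sum_{q\|\fd}\sum_i\|\Pi_{gd_i^*}F_g\|^2\le4\int_{\cY'}\sum_{q\|\fd}\|F_g\|^2.
\]
This completes the proof of \eqref{oneprime}.
\end{proof}

\subsection{Proof of Proposition \ref{propgeo}}
Put $\mathfrak M=\|\cF\|_*^2$. By Lemma \ref{lemtrunc}(iii) it is finite, and heights larger than a suitable $\cC^{O(1)}$ contribute $O(1)$ to each of the weighted integrals below. For $Q^3\le t\le\cC^{O(1)}$ define
\[
\mathfrak S(t)=\int_{\bX_P,\,H\ge t^2}|\cF|^2.
\]
Let $\mathfrak K(t)=\mathsf M(\cD\cap\{y_1\ge t\},\cF)$, with frequencies of kind (a). Let $\mathfrak W(t)=\mathsf M(\{y_1\ge t\},\cF)$, with frequencies of kind (c).

Expand $\mathfrak S(t)$ along $U_P$. The term $T=0$ vanishes. The terms of rank one unfold to $\bX_B$ and give exactly the generic characters, because $\cF_{P_1}=0$. So $\mathfrak S(t)$ is the sum of the masses of kinds (b) and (c) on $\{H\ge t^2\}$. For $t\ge2Q^4$, Lemma \ref{lemhecke} gives
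\[
t\,\mathfrak S(t)\ll(\log Q)\,\frac t{2Q}\,\mathfrak S\Bigl(\frac t{2Q}\Bigr)+Q^3.
\]
For $Q^3\le t\le2Q^4$, \eqref{siegel} and Lemma \ref{lemtrunc}(ii) give $t\,\mathfrak S(t)\lesssim Q^4+Q^{-3}\mathfrak M$. The recursion reaches this range in $O(1/\delta)$ steps. Hence for all our $t$,
\begin{equation}\label{Sbound}
t\,\mathfrak S(t)\lesssim Q^4+Q^{-3}\mathfrak M.
\end{equation}

The same recursion holds for $\mathfrak W$. In the initial range we use Lemma \ref{lemwhit} and a dyadic sum of \eqref{Sbound}. This gives
\[
t\,\mathfrak W(t)\lesssim Q^4+Q^{-3}\mathfrak M.
\]

Now consider $\mathfrak K(t)$ for $t\geq 2Q^4$. A point of $\cD$ with $y_1\ge t$ and $h>cy_1/4Q^2$ has a Lagrangian of height at least $(t/2Q)^2$. So these points contribute $O(\mathfrak S(t/2Q))$, and Lemma \ref{lemhecke} applies to the others. In the initial range $\mathfrak K(t)\lesssim1$. Iterating, and using \eqref{Sbound}, we get
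\[
t\,\mathfrak K(t)\lesssim Q^5+Q^{-2}\mathfrak M.
\]

Finally, expand $\cF$ along $U_1$ on $\cD\cap\{y_1\ge t\}$. The trivial character does not occur, and the frequencies of kind (a) give $\mathfrak K(t)$. The non-zero isotropic $\xi$ unfold to $\bX_B$. There we drop the condition on $h$ and expand along $U_B/U_1$, obtaining the generic characters and $\cF_P$. Thus
\[
\int_{\cD,\,y_1\ge t}|\cF|^2\le\mathfrak K(t)+\mathfrak W(t)+\int_{\bX_B,\,y_1\ge t}|\cF_P|^2\lesssim\frac{Q^5+Q^{-2}\mathfrak M}t,
\]
by Lemma \ref{lemtrunc}(v). Sum over dyadic $t$, and use Lemma \ref{lemtrunc}(ii) for $y_1\le Q^3$. The result is $\mathfrak M\lesssim Q^5+Q^{-2}\mathfrak M$, and hence $\mathfrak M\lesssim Q^5$.

By \eqref{theta} and Lemma \ref{lemtrunc}(iv), it follows that $\int\vartheta|\cE|^2\lesssim\cC^{5\delta}$. Since $\delta$ is arbitrary, this proves Proposition \ref{propgeo}, and with it Theorem \ref{thmC}.\qed

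\section{\bf Adjoint $L$-values and Non-vanishing}\label{secfinal}

Call $\pi\in\cA(\omega)$ \emph{good} if $\sum_{q\in\cQ}|\lambda_\pi(q)|^2\ge|\cQ|/2$.

\begin{lemma}\label{lemadj}
If $\pi$ is good, then $A_\pi\gtrsim1$.
\end{lemma}

\begin{proof}
We have
\[
L^\Sigma(s,\pi_E\times\widetilde\pi_E)=L^\Sigma(s,\pi_E,\As^+)\,L^\Sigma(s,\pi_E,\As^-).
\]
The Asai $L$-functions have the standard analytic properties \cite{Sha,GeSh,GrSh}, tempered local factors, and conductor $\cC^{O(1)}$. By convexity, the leading Laurent coefficient at $s=1$ of the first factor on the right is $\lesssim1$. It therefore suffices to show that the leading coefficient $r$ of the left side is $\gtrsim1$.

Suppose that $\pi_E$ is not cuspidal. Then $r$ is, up to factors $\asymp1$, a product of boundedly many values at $1$ of standard $L$-functions of non-trivial tempered cuspidal representations of $\GL_m(\A_E)$ with $m\le3$. Each of these is $\gtrsim1$ in absolute value. This follows from Siegel's theorem for $m=1$, and from the absence of exceptional zeros for $m=2,3$ \cite{HR,Ban}.

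Suppose that $\pi_E$ is cuspidal. We use positivity, as in \cite{HL}. The Dirichlet coefficients $a_n$ of the left side are non-negative, and a contour shift gives
\[
\sum_na_ne^{-n/X}=rX+O(\cC^AX^{3/4})
\]
for an absolute constant $A$. Take $X=Q^m$, where $m$ is a fixed integer with $m\delta\ge8A$. If $n$ is a product of $m$ distinct primes in $\cQ$, then $n\le2^mX$ and $a_n\ge\prod_{q\mid n}|\lambda_\pi(q)|^2$. Since $\pi$ is good and $|\lambda_\pi(q)|\le3$, these $n$ contribute $\gg|\cQ|^m\gg X(\log Q)^{-m}$. Hence $r\gg(\log Q)^{-m}$.
\end{proof}

\subsection*{Proof of Theorems \ref{thmA} and \ref{thmB}}
If $C_0$ is large, the first formula of Proposition \ref{propfirst} and \eqref{wL} show that $R(\omega)\ge1$. We may therefore assume that $\cC$ is large in terms of $\delta$.

Take $\delta$ small and average the second formula of Proposition \ref{propfirst} over $q\in\cQ$. With respect to the weights $w(\pi)$, the quantity $|\cQ|^{-1}\sum_q|\lambda_\pi(q)|^2$ has mean at least $3/4$. It never exceeds $9$. So the good representations carry a positive proportion of the total weight, and \eqref{wL} gives
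\[
\cC^3\lesssim\sum_{\pi\in\cA(\omega)\text{ good}}\frac{L_\pi}{A_\pi}.
\]
By Cauchy--Schwarz and Lemma \ref{lemadj},
\[
\cC^6\lesssim\Bigl(\sum_{\pi\text{ good},\ L_\pi\ne0}\frac1{A_\pi}\Bigr)\Bigl(\sum_{\pi\in\cA(\omega)}\frac{L_\pi^2}{A_\pi}\Bigr)\lesssim R(\omega)\sum_{\pi\in\cA(\omega)}\frac{L_\pi^2}{A_\pi}.
\]
Divide by $R(\omega)$, sum over $\omega$, and apply Theorem \ref{thmC}. We obtain
\[
\sum_{\omega\in\cX}\frac1{R(\omega)}\lesssim\cC^{-2}.
\]
Since $|\cX|\asymp\cC$, this is Theorem \ref{thmB}. Keeping a single term gives Theorem \ref{thmA}.\qed

\renewcommand\refname{\bf References}
\end{document}
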